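\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{strategy}[thm]{Strategy}
\newtheorem{ttm}{Theorem}
\renewcommand{\thettm}{\Alph{ttm}}
\newtheorem{quest}{Question}

\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\hocolim}{hocolim}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\dfn}[1]{\emph{#1}}

\begin{document}

\title{Families of Legendrian Torus Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
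We determine the homotopy type of the space of Legendrian positive torus knots in the tight $S^3$ whose stabilizations all have one sign, and of the space of Legendrian unknots with arbitrary classical invariants. As corollaries we compute the space of transversal positive torus knots with maximal self-linking number, and we find essential spheres of Legendrian knots, in every odd dimension, that are formally contractible.
\end{abstract}

\maketitle

\section{Introduction}

Etnyre and Honda \cite{EH} used convex surfaces to prove that Legendrian torus knots in the tight $S^3$ are determined by their knot type, Thurston-Bennequin invariant and rotation number. The case of the unknot is due to Eliashberg and Fraser \cite{EF}. These theorems say that certain spaces of embeddings are connected. For coprime $p,q\geq1$ and for $a,b\geq0$, let $\cL^{p,q}_{a,b}$ be the space of Legendrian embeddings $S^1\to S^3$ of the positive $(p,q)$-torus knot with
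$$\tb=pq-p-q-a-b,\qquad r=a-b.$$
Thus $a$ and $b$ count positive and negative stabilizations, and $\cL^{1,1}_{a,b}$ consists of unknots. By \cite{EH,EF}, these are exactly the path components for these knot types.

Much less is known about the topology of the components. K\'alm\'an \cite{Ka} found essential loops in $\cL^{p,q}_{0,0}$ that are smoothly trivial; they are already essential among formal Legendrians \cite{FMP1}. Building on work of Eliashberg and Mishachev \cite{EM}, Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} proved that $\cL^{1,1}_{a,0}\simeq U(2)$. Fern\'andez and Min \cite{FM} then proved that $\cL^{p,q}_{0,0}\simeq U(2)\times S^1$ for $p,q\geq2$. (See \cite{CN,MA} for other recent work on these spaces.) They asked whether the same answer holds for $\cL^{p,q}_{a,0}$, and expected that it does. It turns out to depend on the arithmetic of $a$. In this paper we prove:

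\begin{ttm}\label{A}
Let $p,q\geq2$, let $\Sigma=\{ip+jq: i,j\geq0\}$, and let $k$ be the number of elements of $\Sigma$ smaller than $a$. Then
$$\cL^{p,q}_{a,0}\cong\cL^{p,q}_{0,a}\simeq
\begin{cases}U(2)\times S^1&\text{if } a\in\Sigma,\\
U(2)\times S^1\times S^{2k-1}&\text{if } a\notin\Sigma.\end{cases}$$
\end{ttm}

The classification in \cite{EH} says that formally isotopic Legendrian torus knots are Legendrian isotopic. The natural version of this for families is false, and in the above range we can say exactly when.

\begin{ttm}\label{B}
The inclusion of $\cL^{p,q}_{a,0}$ in the space of formal Legendrian embeddings is injective on all homotopy groups if and only if $a\in\Sigma$. If $a\notin\Sigma$, then an element of infinite order in $\pi_{2k-1}$ is formally trivial.
\end{ttm}

\noindent
For example, right-handed trefoils with $\tb=0$ carry an essential loop that is formally contractible. More generally, the $(2,2g+1)$-torus knot gives such an $a$-sphere for every odd $a<2g$. The existence of such a family, for any knot and in any positive dimension, was asked in \cite[Question~1.1]{FM}, and we know of no earlier example in a tight $3$-manifold. The extra spheres disappear on passing to transversal knots.

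\begin{ttm}\label{C}
For $p,q\geq 2$, the space of transversal embeddings of the positive $(p,q)$-torus knot with self-linking number $pq-p-q$ is homotopy equivalent to $U(2)$.
\end{ttm}

For the unknot we can also allow stabilizations of both signs. Let $\Rat_k$ be the space of based rational maps of degree $k$ from the Riemann sphere to itself, studied by Segal \cite{Se}.

\begin{ttm}\label{D}
For all $a,b\geq0$ we have $\cL^{1,1}_{a,b}\simeq U(2)\times\Rat_{\min(a,b)}$.
\end{ttm}

\noindent
This determines every component of the space of Legendrian unknots. The fact that something new must happen when $a,b>0$ is attributed to Fern\'andez in \cite{FM}.

Our results do not cover all the knots classified in \cite{EH}, and we leave the following open.

\begin{quest}
What is the homotopy type of $\cL^{p,q}_{a,b}$ when $p,q\geq2$ and $a,b>0$? What happens for negative torus knots and for the figure eight knot?
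\end{quest}

\section{Spaces of Legendrian knots}

Contact structures are positive and cooriented. An \dfn{equivalence} is a weak homotopy equivalence, and posets are identified with their nerves. For an oriented Legendrian knot we write $\slk=\tb-r$, the self-linking number of its positive push-off. Bennequin's inequality \cite{Be} gives $\slk\leq-1$ for unknots and $\tb+|r|\leq pq-p-q$ for positive torus knots. A \dfn{formal Legendrian embedding} is an embedding together with a homotopy of its derivative, through nonzero vectors, into the contact planes. An embedding is \dfn{long} if it has a prescribed value and a prescribed Legendrian derivative at the base point of $S^1$.

\begin{thm}[Eliashberg-Mishachev \cite{EM}; see also \cite{FMP}]\label{EMthm}
The space of tight contact structures on $S^3$ with a prescribed plane at one point is contractible. So is the space of tight structures on a ball with a prescribed germ along a convex boundary whose dividing set is connected.
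\end{thm}

\begin{thm}[Hatcher \cite{Ha1,Ha2}]\label{hatcher}
The space of long smooth unknots is contractible. For a nontrivial torus knot, the orbit map from $SO(4)$ to its space of smooth embeddings is an equivalence. Hence its space of long embeddings is equivalent to the circle of rotations about the tangent at the base point.
\end{thm}

Fix $\cL=\cL^{p,q}_{a,b}$. Let $\cL_*\subset\cL$ consist of the long embeddings, and let $\cK_*$ be the corresponding smooth space. Fix $K\in\cK_*$, and identify a tube $\nu K$ with a standard neighborhood of a Legendrian knot with the given $\tb$. Let $\cX$ be the space of tight structures on $S^3$ that have this germ along $\nu K$ and give $K$ the rotation number $a-b$.

\begin{lem}\label{reduction}
We have $\cL\simeq U(2)\times\cL_*$, and the homotopy fiber of $\cL_*\to\cK_*$ is $\cX$. If $p,q\geq2$, then $\cL_*$ is equivalent to the space $\cX'$ of all tight structures for which $K$ is Legendrian with the given invariants.
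\end{lem}

\begin{proof}
This is essentially in \cite{FMP,FM}. The group $U(2)$ acts simply transitively on unit Legendrian vectors, which gives the splitting. Consider pairs $(\xi,\gamma)$, where $\xi$ is tight and standard at the base point, and $\gamma\in\cK_*$ is Legendrian for $\xi$ with the given invariants. The space of pairs fibers over the contractible space of such $\xi$ with fiber $\cL_*$. It also fibers over $\cK_*$, and by the Legendrian neighborhood theorem with parameters the fiber is equivalent to $\cX$. For the last claim, restrict to the circle of rotations in $\cK_*$ and undo the rotation.
\end{proof}

Our approach to $\cX$ is a many-parameter form of the isotopy discretization of Colin and Honda \cite{Co,Ho2}.

\begin{strategy}\label{strat}
Choose a surface in the knot complement.
\begin{enumerate}
\item Resolve $\cX$ by systems of disjoint convex copies of the surface.
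\item Show that the structures on the complementary pieces form contractible spaces.
\item Compute the resulting complex of dividing sets.
\end{enumerate}
\end{strategy}

\section{Convexity in families}

We assume the theory of convex surfaces and bypasses, as in \cite{Gi1,Ho1,EH}. Surfaces with boundary have a standard collar foliated by Legendrian ruling curves. We need Giroux flexibility with parameters (see \cite{Gi1,GM} and \cite[Section~2]{FMP}):
\begin{itemize}
\item The germs of contact structures along a surface that are divided by a fixed $\Gamma$ form a contractible space. If $\Gamma$ consists of arcs, we may instead fix only its isotopy class, which is itself contractible.
\item Restriction to the germ along a convex surface is a Serre fibration.
\end{itemize}
In particular, the homotopy type of the space of tight structures on a manifold with convex boundary depends only on the dividing set, and edges may be rounded.

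Let $S$ be a disk or an annulus, and let $S\times[0,1]\subset M$. Let $\cX$ be a union of components of the space of tight structures on $M$ with a prescribed germ along a closed set. We assume that this set meets $S\times[0,1]$ in $\partial S\times[0,1]$, and that the germ gives each $S\times\{t\}$ a standard collar. A \dfn{cut at height $t$} is the graph of a function $S\to(0,1)$ equal to $t$ near $\partial S$.

For heights $\mathbf t=(t_0<\dots<t_l)$ and isotopy classes $\mathbf\Gamma=(\Gamma_0,\dots,\Gamma_l)$, let $\cX(\mathbf t,\mathbf\Gamma)$ be the space of $\xi\in\cX$ together with disjoint convex cuts having these heights and dividing sets. Forgetting cuts makes the disjoint union of these spaces into a semi-simplicial space.

\begin{lem}[Cutting Lemma]\label{cut}
The realization of this semi-simplicial space maps to $\cX$ by an equivalence. If all $\Gamma_i$ consist of arcs, then $\cX(\mathbf t,\mathbf\Gamma)$ is equivalent to a union of components of the product of the spaces of tight structures on the complementary pieces.
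\end{lem}

\begin{proof}
Convexity and disjointness are open conditions. Since convex surfaces are generic, every $\xi$ has a convex cut lying above any given finite set of cuts. So we have an augmented topological flag complex in which vertices exist locally over the base, and any finite set of vertices in a fiber has a common successor. By \cite[Theorem~6.2]{GRW}, the augmentation of such a complex is an equivalence.

The systems of cuts with heights $\mathbf t$ form a convex set, so by isotopy extension we may take the cuts to be the surfaces $S\times\{t_i\}$. Now restrict to the contractible space of germs along them. The fiber consists of those structures on the pieces whose union lies in $\cX$. By Gray stability this is a union of components.
\end{proof}

Let $W$ be a solid torus with convex boundary and an oriented meridian. Call a tight structure on $W$ \dfn{extremal} if a meridional ruling curve has $\slk=-1$. The first part of the next lemma also follows from \cite{FMP}.

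\begin{lem}\label{extremal}
The space of extremal structures on $W$ is empty or contractible. A tight structure is extremal if some meridian on $\partial W$ is positively transverse with self-linking number $-1$.
\end{lem}

\begin{proof}
If the boundary of a convex meridional disk has $\tb=-n$, then it has $\slk=2\chi(R_-)-2n-1$. This equals $-1$ only if $R_-$ consists of $n$ half-disks. So only one dividing set occurs, and all the pieces are balls. If the space is nonempty, then each $\cX(\mathbf t,\mathbf\Gamma)$ is contractible by Theorem~\ref{EMthm}. The Cutting Lemma then identifies the space with the nerve of the ordered set $(0,1)$.

For the second claim, make the given meridian $\mu$ transverse to the dividing set, and write the structure near $\partial W$ as $\ker(\beta+u\,dt)$. Legendrian realization gives a form $\beta_1$, for the same $u$, that vanishes along $\mu$. On the segment from $\beta$ to $\beta_1$ the curve $\mu$ stays positively transverse until the end. Hence its Legendrian realization has $\slk=-1$. That realization is obtained from a ruling curve by stabilizations, so the ruling curve has $\slk\geq-1$. Bennequin's inequality gives equality.
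\end{proof}

\section{Monotone maps of the circle}

In this section we carry out Step 3 of Strategy~\ref{strat} for torus knots. No contact geometry is involved. Odd spheres arise from a related kind of cyclic dynamics in \cite{AA}.

Let $\Lambda(m,n)$ be the set of nondecreasing maps $h\colon\Z\to\Z$ with $h(x+m)=h(x)+n$. It is a lattice under the pointwise order. Write $\tau(x)=x+1$, and define $h^\dagger\in\Lambda(n,m)$ by
$$h^\dagger(x)\leq i\iff x\leq h(i).$$
The \dfn{slope} of $\phi\in\Lambda(N,N)$ is $\rho(\phi)=\lim_j\phi^j(x)/jN$. It is nondecreasing in $\phi$, and $\rho(fg)=\rho(gf)$. If $\rho(\phi)=u/d$ in lowest terms, then every periodic orbit of $\phi$ on $\Z/N$ has length $d$. If there are $g_0$ such orbits, then $g_0d\leq N$, and listing the periodic points in increasing order conjugates $\phi$ on them to $\tau^{g_0u}$. For a bounded interval $I$, let
$$\cP_N(I)=\{\phi\in\Lambda(N,N):\rho(\phi)\in I\}.$$
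Let $S_G$ be the nerve of the category with objects $1,\dots,G$ and morphism sets $\Lambda(g,g')$. This is a truncation of the paracyclic category. Note that $S_1=B\Z$ is a circle.

\begin{thm}\label{comb}
If $I$ contains a multiple of $1/N$, then $\cP_N(I)$ is contractible. Otherwise $\cP_N(I)$ is equivalent to the join of the spaces $S_{\lfloor N/d\rfloor}$, one for each reduced fraction $u/d\in I$ with $d\leq N$, and conjugation by $\tau$ acts trivially on its homology. The space $S_G$ has the homology of $S^{2G-1}$.
\end{thm}

We will use the following form of Quillen's Theorem A \cite{Q}. Suppose a poset is the union of downward closed subsets $Q_x$, which depend monotonically on an element $x$ of another poset. Suppose also that the indices $x$ for which $Q_x$ contains any given element form a contractible poset. Then $\hocolim Q_x$ is equivalent to the union.

\subsection{Spaces of intertwiners}

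Let $A\in\Lambda(m,m)$ and $B\in\Lambda(n,n)$, and put $\Theta h=BhA$ for $h\in\Lambda(m,n)$. The operator $\Theta$ preserves maxima and minima. Let $H(\Theta)$ be the set of intervals $[h,h']$ with $\Theta h'\leq h\leq h'$, ordered by inclusion.

\begin{lem}\label{H}
If $\rho(A)+\rho(B)<0$, then $H(\Theta)$ is contractible. If $\rho(A)+\rho(B)=0$, then the inclusion of the discrete set of fixed points of $\Theta$ in $H(\Theta)$ is an equivalence.
\end{lem}

\begin{proof}
Taking the minimum of both endpoints gives an order preserving map $\wedge\colon H(\Theta)\times H(\Theta)\to H(\Theta)$. Given a finite subset $F$, let $c$ be the maximum of all its upper endpoints. Then $\Theta c\leq c$, and the one-point intervals $\Theta^jc$ and $\Theta^{j+1}c$ are both contained in $[\Theta^{j+1}c,\Theta^jc]\in H(\Theta)$. So the inclusion of $F$, which is $J\mapsto J\wedge c$, is homotopic to $J\mapsto J\wedge\Theta^jc$ for every $j$.

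In the first case $\Theta^jc\to-\infty$, so the latter map is eventually constant. Moreover $H(\Theta)$ is nonempty, as it contains $\max_{j\geq0}\Theta^jh$ for any $h$.

In the second case, for $[h,h']\in H(\Theta)$ the sequences $\Theta^jh$ and $\Theta^jh'$ are bounded, nonincreasing and interlaced. They therefore end at a common fixed point, which is constant on components. If all elements of $F$ have the same fixed point, then $\Theta^jc$ ends there too, and again the map is eventually constant.
\end{proof}

\subsection{Adding one slope}

Suppose $I$ has a largest element $s=u/d$, in lowest terms, with $d\leq N$. Put $I'=I\setminus\{s\}$ and $G=\lfloor N/d\rfloor$. For $1\leq g\leq G$ let $m=gd$, and let $R=\tau^{gu}\in\Lambda(m,m)$, which has slope $s$. Define
$$H_g(\phi)=\{[h,h']\subset\Lambda(m,N):\phi h'\leq hR\},\qquad
E_g=\hocolim_{\phi\in\cP_N(I)}H_g(\phi).$$
Here $H_g(\phi)$ is contravariant in $\phi$ by inclusion, and contravariant in $g$ by precomposition. Let
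$$\cE=\{e\in\Lambda(m,m): e\leq\id,\ \rho(Re)\in I\},\qquad\cE'=\cE\setminus\{\id\}.$$

\begin{lem}\label{E}
If $gd<N$, then $E_g$ is contractible. If $gd=N$, then $E_g$ is equivalent to the join $\{\tau^i:i\in\Z\}*\cE'$.
\end{lem}

\begin{proof}
The condition $\phi h'\leq hR$ is equivalent to $\phi\leq hR(h')^\dagger$. The right side has slope $\rho(R(h')^\dagger h)$, and $(h')^\dagger h\leq\id$. So an interval lies in some $H_g(\phi)$ exactly when $(h')^\dagger h\in\cE$, and then there is a largest such $\phi$. Applying Quillen's theorem twice gives
$$E_g\simeq\bigcup_{e\in\cE}O_e\simeq\hocolim_{e\in\cE}O_e,\qquad O_e=\{[h,h']:(h')^\dagger h\geq e\}.$$
The inequality defining $O_e$ says that $h(i)\geq h'(e(i)-1)+1$ for all $i$. Thus $O_e=H(\Theta)$ for $\Theta h=\tau h\tau^{-1}e$. The sum of slopes in Lemma~\ref{H} is
$$\frac1N+\rho(\tau^{-1}e)\leq\frac1N-\frac1m,$$
with equality only if $e=\id$. Hence $O_e$ is contractible unless $m=N$ and $e=\id$. In that case it is equivalent to the set of translations. Since $\id$ is the maximum of $\cE$, both claims follow.
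\end{proof}

\begin{lem}\label{join}
If $I'$ is empty, then $\cP_N(I)\simeq\hocolim_gE_g$. If all $E_g$ are contractible, then $\cP_N(I)\simeq\cP_N(I')*S_G$.
\end{lem}

\begin{proof}
Let $Z(\phi)=\hocolim_gH_g(\phi)$. It maps naturally to $S_G$, and this map is an equivalence if $\rho(\phi)<s$, by Lemma~\ref{H}.

Suppose instead that $\rho(\phi)=s$, and that $\phi$ has $g_0\leq G$ periodic orbits. Then $H_g(\phi)$ is equivalent to the set of $h$ with $\phi h=hR$. Such an $h$ takes periodic values, so it is a monotone map $\kappa$ to the list of periodic points. This map satisfies $\kappa(i+gu)=\kappa(i)+g_0u$ and $\kappa(i+gd)=\kappa(i)+g_0d$, which says exactly that $\kappa\in\Lambda(g,g_0)$. So $Z(\phi)$ is the homotopy colimit of a representable functor, and is contractible.

A simplex of $\cP_N(I)$ that is not in $\cP_N(I')$ has top vertex of slope $s$. It follows that $\cP_N(I)$ is the homotopy pushout of
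$$\cP_N(I')\longleftarrow\hocolim_{\cP_N(I')}Z\longrightarrow\hocolim_{\cP_N(I)}Z=\hocolim_gE_g.$$
The middle term is equivalent to $\cP_N(I')\times S_G$. If all $E_g$ are contractible, then the right term is equivalent to $S_G$, and the two arrows are the projections.
\end{proof}

The reflection $\phi(x)\mapsto-\phi(-x)$ gives the same statement for a smallest element of $I$.

\begin{proof}[Proof of Theorem~\ref{comb}]
If $I$ contains no multiple of $1/N$, then always $gd<N$. Adding one slope at a time gives the join. Conjugation by $\tau$ acts on each pushout diagram through $h\mapsto\tau h$, and it commutes with the maps to $S_G$. By induction it acts trivially on homology.

Next let $I=\{u/d\}$ with $N=Gd$. The inclusions $\Lambda(g,G)\subset\Lambda(gd,N)$ map all our constructions for $\cP_G(\{u\})$ to those for $\cP_N(I)$. We claim that they induce equivalences on every $E_g$. By Lemma~\ref{E} we need only compare the two posets $\cE'$ for $g=G$. In both, the elements are the maps $e\leq\id$, $e\neq\id$, that fix a whole residue class mod $G$. Those fixing a given nonempty set of classes are closed under minima, and they exist exactly when the set is proper. By the nerve theorem both posets are, compatibly, equivalent to the boundary of a $(G-1)$-simplex. This proves the claim, so $\cP_N(I)\simeq\cP_G(\{u\})$ by Lemma~\ref{join}. An element $\phi$ of the latter poset agrees somewhere with $\tau^{uG}$. Hence the poset is contracted by $\phi\geq\phi\wedge\tau^{uG}\leq\tau^{uG}$.

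For a general $I$ containing a multiple of $1/N$, start from the smallest such multiple. Add the slopes below it one at a time, and then those above it. Each step replaces a contractible space by its join with $S_G$, provided all $E_g$ are contractible. This needs proof only when the new slope $s$ is a multiple of $1/N$ and $g=G$. Then $s-1/N$ has already been included, so $\tau^{-1}\in\cE'$. Hence $\cE'$ is contracted by $e\leq e\vee\tau^{-1}\geq\tau^{-1}$, and $E_G$ is contractible.

Finally take $N=2G+1$. The only slope strictly between $G/N$ and $(G+1)/N$ is $1/2$, and the only map of slope $G/N$ is $\tau^G$. So the contractible poset $\cP_N([G/N,1/2])$ is obtained from $\cP_N(\{1/2\})\simeq S_G$ by coning off the elements above $\tau^G$. The map $\phi\mapsto\phi\wedge\tau^{G+1}$ retracts these elements onto the proper part of the Boolean lattice $[\tau^G,\tau^{G+1}]$, which is a sphere of dimension $N-2$. Thus $S_G$ has the homology of $S^{2G-1}$.
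\end{proof}

\section{Torus Knots}

Let $p,q\geq2$. Complex conjugation of $S^3\subset\C^2$ changes the sign of $r$, so it suffices to study $\cL^{p,q}_{0,a}$. Put $N=p+q+a$. Then
$$\tb(K)=pq-N,\qquad\slk(K)=pq-p-q.$$
We take $K$ to be a regular orbit of the circle action on $S^3$ with weights $(p,q)$. Let $v$ generate this action, and call a surface \dfn{vertical} if it is a union of orbits. On $\nu K$ use coordinates $w\in\C$ and $z\in\R/\Z$ with $v=\partial_z$. The product framing is $pq$, so as our standard germ we may take
$$\ker\re(e^{2\pi iNz}dw).$$
In this model the vertical surface over an embedded curve with tangent angle $\vartheta$ is convex. It is divided by $\zeta\in\frac12\Z$, where
\begin{equation}\label{zeta}
\zeta=Nz+\vartheta/2\pi.
\end{equation}

For $t\in[0,1]$ choose disjoint arcs in the orbit space, each separating the two singular fibers. The arc with parameter $t$ leaves $\nu K$ along the ray $\arg w=t$ and returns along $\arg w=\pi-t$, so larger values of $t$ lie to the left. Over these arcs lie vertical annuli $A\times\{t\}$, to which we apply the Cutting Lemma. We orient $A$ by $(\partial_\sigma,v)$, where $\sigma$ is the parameter along the arc.

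Extend $z$ over $A\times[0,1]$. The \dfn{slope} of a curve on a vertical torus is its change in $z$ per circuit of the base curve. The torus formed by $A$ and $K$ bounds a solid torus on each side. Let $s_+$ and $s_-$ be the meridional slopes on the left and right. Their denominators are $p$ and $q$ in some order, and $|s_+-s_-|=1/pq$.

\subsection{Dividing sets on the annulus}

On each boundary component of $A$, the \dfn{$i$th negative interval} is $i-\frac12<\zeta<i$. Here $\vartheta=t$ at the initial end and $\vartheta=-t$ at the final end.

\begin{lem}\label{pure}
On any convex cut, each component of $R_-$ is a disk containing exactly one negative interval of the final boundary. Each component of $R_+$ contains exactly one positive interval of the initial boundary.
\end{lem}

\begin{proof}
If no dividing arc crossed the annulus, we could realize a core curve as a Legendrian knot with $\tb=pq$, contrary to Bennequin's inequality. So some arc crosses, and all regions are disks.

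Let $c$ be a Legendrian core curve meeting the dividing set in $2n_c$ points. Let $A'$ and $A''$ be the initial and final annuli that it cuts off. We have
$$r(c)-r(K)=\chi(A'_+)-\chi(A'_-),\qquad \tb(c)-\tb(K)=N-n_c,$$
and $\chi(A'_+)+\chi(A'_-)=N+n_c$. Together with the analogous formulas for $A''$, this gives
$$0\geq\slk(c)-\slk(K)=2(\chi(A'_-)-n_c)=2(\chi(A''_+)-n_c).$$
Suppose a component of $R_-$ misses the final boundary. Let $A'$ be a neighborhood of the initial boundary, this component, and the disks between them. Then $\chi(A'_-)>n_c$, a contradiction. Likewise every component of $R_+$ meets the initial boundary. Finally, a component of $R_-$ with two final intervals would separate some component of $R_+$ from the initial boundary, and symmetrically for $R_+$.
\end{proof}

So the dividing set is encoded by a map $\phi\in\Lambda(N,N)$. In the universal cover, $R_-$ joins the $i$th initial negative interval to the $\phi(i)$th final one. We denote this dividing set by $\Gamma(\phi)$.

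\begin{lem}\label{horizontal}
Every $\Gamma(\phi)$ divides a foliation $\ker\beta$ that is standard near $\partial A$ and has $\beta(v)\geq0$.
\end{lem}

\begin{proof}
Near each end take $\beta=\cos(2\pi\zeta)\,d\sigma+\epsilon(\sigma)\,d\zeta$, where $\epsilon$ vanishes near the boundary and is positive farther in. The flow runs from the positive strips into the negative strips. Join the two ends by the suspension of a circle diffeomorphism that carries the closure of the $i$th negative interval into the $\phi(i)$th. The forward saturation of the negative strips is a union of disks with incidence pattern $\phi$. A slight tilt of its boundary makes it a dividing set.
\end{proof}

Now fix heights $t_0<\dots<t_l$ and maps $\phi_0,\dots,\phi_l$. Let $X$ be the union of $\nu K$ and the annuli $A\times\{t_i\}$, with dividing sets $\Gamma(\phi_i)$. The pieces of $S^3\setminus X$ are solid tori with vertical boundary: one on the left, one on the right, and $l$ \dfn{slabs} between consecutive annuli. Orient the base curve of each piece as a boundary, and orient its meridian to cover that curve positively. Call a piece \dfn{admissible} if its dividing slope is less than its meridional slope.

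\begin{lem}\label{admissible}
All pieces are admissible if and only if $\phi_0\leq\dots\leq\phi_l$, $s_-<\rho(\phi_0)$ and $\rho(\phi_l)<s_+$. This holds whenever the cuts come from some $\xi\in\cX$.
\end{lem}

\begin{proof}
By \eqref{zeta}, the dividing set on the boundary of a piece is found by continuing $\zeta$ as the tangent to the base curve turns. For the two outer pieces this matches final and initial intervals having the same label. The negative region then retracts to the graph with edges $i\to\phi(i)$, whose cycles have slope $\rho(\phi)$. This gives the conditions on $\phi_0$ and $\phi_l$.

Consider a slab with $\phi$ on its right and $\phi'$ on its left. Its boundary runs forward along the first annulus and backward along the second. At each end the tangent makes a half turn, which shifts $\zeta$ by $\frac12$. Start at the $y$th initial negative interval and cross the first annulus to $i=\phi(y)$. On the second annulus we arrive in the positive interval between the negative intervals $i-1$ and $i$. This is joined to the initial positive interval between $x-1$ and $x$, where $x=(\phi')^\dagger(i)$. The last half turn brings us to the negative interval $x-1$. So the dividing slope is $\rho(\psi)$ for $\psi=\tau^{-1}(\phi')^\dagger\phi$, while the meridian has slope $0$. Now $\rho(\psi)<0$ if and only if $\psi(y)<y$ for all $y$, and this says that $\phi\leq\phi'$.

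A tight solid torus has no meridional dividing curves. It contains boundary-parallel convex tori of every slope that is met in turning downward from the meridian to its dividing slope \cite{Ho1}. So a tight piece that is not admissible contains one whose dividing curves are parallel to the fibers. A Legendrian divide on it would be a $(p,q)$-torus knot with $\tb=pq$, which is impossible.
\end{proof}

In particular $s_-<s_+$. Write $\cP=\cP_N((s_-,s_+))$.

\begin{prop}\label{model}
There is an equivalence $\cX\simeq\cP$. Under it, the time $1/N$ flow of $v$ corresponds to conjugation by $\tau$.
\end{prop}

\begin{proof}
We show that $\cX(\mathbf t,\mathbf\Gamma)$ is contractible whenever all pieces are admissible. Fix a germ along $X$ using Lemma~\ref{horizontal}, so that its contact form $\lambda$ has $\lambda(v)\geq0$ on $X$. Let $\eta$ be a $1$-form with $\eta(v)=1$, and let $\lambda_\epsilon=\lambda+\epsilon\eta$ for small $\epsilon>0$. This form is contact and has $\lambda_\epsilon(v)>0$ on $X$. The boundaries of the pieces remain convex with the same dividing sets, and $K$ becomes its own positive push-off.

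On the boundary of a piece, the characteristic foliation is now a suspension. Its return map $f$ has translation number equal to the dividing slope, and this is less than the meridional slope $u/d$. The function $\frac1d\sum_{j<d}f^j$ conjugates $f$ to a map that is everywhere below translation by $u/d$. Hence the boundary is foliated by positively transverse meridians, which are also transverse to $v$.

\smallskip
\noindent\emph{Uniqueness.} Suppose the germ extends to $\xi\in\cX$, and perturb $\xi$ as above. Over $X$, projection identifies the contact planes with $TS^3/\langle v\rangle$. Both bundles are trivial on $S^3$, and comparing their trivializations gives a class $\omega\in H^1(X;\Z)$. With a suitable sign for $\omega$, we have
$$\slk(K)=pq-p-q-\omega(K),\qquad\slk(\mu)=-1-\omega(\mu)$$
for the transverse meridian $\mu$ of any piece. The first constant is the self-linking number of $K$ in the standard structure, which is everywhere transverse to $v$. The second arises because $TS^3/\langle v\rangle$ is the tangent bundle of a meridional disk transverse to $v$, and the characteristic foliation projects to the tangent of its boundary.

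Thus $\omega(K)=0$, while $\omega(\mu)\geq0$ by Bennequin's inequality. In $H_1(X)$, the class of $K$ is a sum of the meridians, with coefficients $p$ and $q$ for the two outer pieces and $pq$ for each slab. Indeed the base curves cancel, and what remains is $pq(s_+-s_-)=1$ times the fiber. So $\omega(\mu)=0$ for every piece. By Lemma~\ref{extremal} all pieces are extremal, and $\cX(\mathbf t,\mathbf\Gamma)$ is empty or contractible.

\smallskip
\noindent\emph{Existence.} We use a standard construction of structures transverse to a Seifert fibration (compare \cite{EHN,Gi2}). On each piece choose coordinates $(\varrho,\varphi,z')\in D^2\times S^1$ in which the fibers are linear. We may arrange that the transverse meridians are level sets of $z'$, and that $\partial_\varrho$ is Legendrian near the boundary. There the perturbed germ is $\ker(dz'+F\,d\varphi)$, with $F>0$ and $\partial_\varrho F>0$. Extend $F$ so that it increases with $\varrho$ and equals $\varrho^2$ near the core. The value of this form on the fiber direction is an affine function of $F$. It is positive at the core and on the boundary, and so it is positive everywhere.

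We obtain a contact structure on $S^3$ transverse to $v$. A contact structure transverse to a Seifert fibration is tight \cite{LM,Ma}. Also $\omega=0$, so $\slk(K)=pq-p-q$. Now lift the path of convex germs from $\lambda_\epsilon$ back to $\lambda$. By Gray stability the result lies in $\cX$.

\smallskip
The Cutting Lemma now identifies $\cX$ with the poset of pairs $(\phi,t)\in\cP\times(0,1)$, where $(\phi,t)<(\phi',t')$ means $\phi\leq\phi'$ and $t<t'$. The preimage of $\{\phi\leq\phi_0\}$ in this poset is directed, so the projection to $\cP$ is an equivalence. The time $1/N$ flow preserves the model and the annuli, and adds $1$ to all labels.
\end{proof}

\subsection{Legendrian Torus Knots}

\begin{proof}[Proof of Theorem~\ref{A}]
The slopes $s_\pm$ are Farey neighbors. So the pairs $(u,d)$ with $d>0$ and $s_-<u/d<s_+$, reduced or not, correspond to pairs $i,j\geq1$, with $d=ip+jq$. Hence $(s_-,s_+)$ contains a multiple of $1/N$ exactly when $a\in\Sigma$. In that case $\cX$ is contractible, by Proposition~\ref{model} and Theorem~\ref{comb}.

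Suppose $a\notin\Sigma$. Then $a<pq$, so each element of $\Sigma$ below $a$ has a unique expression $ip+jq$. It follows that the numbers $\lfloor N/d\rfloor$ in Theorem~\ref{comb} add up to $k$. Thus $\cX$ has the homology of $S^{2k-1}$. If the join has at least two factors, then it is simply connected. If it has one factor, then $N<p+2q<2(p+q)$, and that factor is the circle $S_1$. In both cases $\cX\simeq S^{2k-1}$.

By Lemma~\ref{reduction}, $\cL_*\simeq\cX'$. Recording the contact plane at the base point fibers $\cX'$ over a circle, with fiber equivalent to $\cX$. The flow of $v$ turns the plane of our model once in time $1/N$. So the monodromy is conjugation by $\tau$. When $\cX$ is a sphere this has degree one, and so it is homotopic to the identity. Therefore $\cL_*\simeq S^1\times\cX$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The factor $U(2)$ also splits off the space of formal Legendrian embeddings, so we may work with long embeddings. If $a\in\Sigma$, then $\cL_*\to\cK_*$ is an equivalence. It factors through the formal space, which gives injectivity.

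If $a\notin\Sigma$, the generator of $\pi_{2k-1}(\cX)$ gives a class of infinite order in $\cL_*$ that is trivial in $\cK_*$. Make the members of this family agree near the base point, and stabilize them there until the number of stabilizations lies in $\Sigma$. The new family is still smoothly trivial, so it is contractible through Legendrians by the first case. Stabilization is invertible up to homotopy on formal Legendrians, since next to the zigzag one may insert a formal arc with the opposite invariants. Hence the original family is formally contractible.
\end{proof}

\subsection{Transversal Torus Knots}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\cX^\pitchfork$ be the space of tight structures for which $K$ is positively transverse with self-linking number $pq-p-q$. A compact family in $\cX^\pitchfork$ can be deformed to agree with one model near $K$. In this model $K$ has convex neighborhoods that are standard neighborhoods of its Legendrian approximations, with $a$ as large as we please. So the family lies in a copy of $\cX$ inside $\cX^\pitchfork$, with $a\in\Sigma$. Thus $\cX^\pitchfork$ is contractible.

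By Theorem~\ref{hatcher}, the orbit map from $SO(4)$ to the space of pairs consisting of a tight structure and such a transversal embedding is therefore an equivalence. The space of pairs also fibers over the space of tight structures, which is equivalent to $SO(4)/U(2)$ by Theorem~\ref{EMthm}. Comparing fibers proves the theorem.
\end{proof}

\section{Unknots}

Put $m=a+b$ and $n=m+1$. Let $D\subset\C$ be the unit disk. Let $\Rat_{a,b}$ be the space of coprime monic polynomials $P,Q$ of degrees $a,b$ with roots in the interior of $D$. This is a space of pairs of disjoint divisors, so up to homeomorphism we may equally let the roots range over $\C$. For $b\geq a$, division of $Q$ by $P$ with remainder then gives $\Rat_{a,b}\cong\C^{b-a}\times\Rat_a$, and symmetrically for $a\geq b$. By Lemma~\ref{reduction} and Theorem~\ref{hatcher}, it suffices to prove that $\cX\simeq\Rat_{a,b}$. We do this by showing that both spaces satisfy the same recursion.

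\subsection{Contact structures from polynomials}

The knot complement is $V=D\times\R/2\pi\Z$, with coordinates $(w,\theta)$. Say that $\xi$ is \dfn{fibered} over a curve $c\subset D$ if, near $c\times S^1$, it is the kernel of
$$\lambda_f=\re(e^{i\theta}f(w)\,dw)$$
for some smooth nowhere zero $f$. Then $c\times S^1$ is convex and is divided by $\theta+\arg f+\vartheta\in\pi\Z$. (Structures tangent to the fibers away from finitely many of them go back to \cite{Gi2}.)

Say that $\xi$ has \dfn{type $(a,b)$} over a disk if it is tight there, it is fibered over the boundary with $f$ of winding number $a+b$, and its Euler number on a meridional disk relative to $\partial_\theta$ is $b-a$. The boundary slope is then $-(a+b+1)$. We use two consequences of the classification on solid tori \cite{Ho1}.
\begin{itemize}
\item There is one isotopy class of each type with $a,b\geq0$, and there is no other tight structure with winding number at least $-1$.
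\item Gluing on a piece of type $(1,0)$ or $(0,1)$ along a fibered annulus attaches a basic slice. This preserves tightness and adds the types.
\end{itemize}
So $\cX$ is equivalent to the space $\cX_{a,b}$ of structures of type $(a,b)$ over $D$ with $f(1)>0$. By Lemma~\ref{extremal}, with one orientation of the meridian or the other, this space is contractible if $ab=0$.

Given $(P,Q)\in\Rat_{a,b}$, let $f=PQ/(PQ)(1)$. Choose a function $u$, supported near the roots, that equals $1$ near the roots of $P$ and $-1$ near those of $Q$. Put
$$\lambda=\lambda_f+\epsilon u\,\bigl(d\theta+\epsilon(x\,dy-y\,dx)\bigr),\qquad w=x+iy.$$
Where $u=\pm1$, the coefficient of $\lambda\wedge d\lambda$ is at least $|f|^2-\epsilon^2|f|+2\epsilon^3$. Elsewhere $|f|$ is bounded below. So $\lambda$ is contact for all small $\epsilon$. We choose $u$ and $\epsilon$ continuously in $(P,Q)$ by a partition of unity.

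If there is a single root, we may deform $u$ to a constant. The structure is then transverse to $\partial_\theta$. Straightening the Legendrian lifts of the radii embeds it in $\ker(\pm d\theta+\varrho^2d\varphi)$, so it is tight. Its meridional disk has one saddle, whose sign is that of $u$, so its type is $(1,0)$ or $(0,1)$. In general we may cut $D$ between distinct roots, and use gluing and the connectedness of $\Rat_{a,b}$. This shows that $\ker\lambda$ has type $(a,b)$. We have defined a map
$$\iota\colon\Rat_{a,b}\to\cX_{a,b}.$$

Assume now that $m\geq1$. For $1\leq j\leq2m$ choose small concentric half-disks $B_j^-\subset B_j\subset B_j^+$ in $D$ centered at $w_j=e^{i\pi j/n}$. Note that two of the $2n$ points $w_j$ are left out. For $I\subset\{1,\dots,2m\}$ we define two spaces.
\begin{itemize}
\item $\cX_I\subset\cX_{a,b}$ consists of the structures whose type over $B_j$ is $(1,0)$ for odd $j\in I$ and $(0,1)$ for even $j\in I$.
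\item $Y_I\subset\Rat_{a,b}$ is the open set where, for each $j\in I$, the half-disk $B_j^+$ contains exactly one root. This root lies in the interior of $B_j^-$, and it belongs to $P$ for odd $j$ and to $Q$ for even $j$.
\end{itemize}
We take the supports of $u$ small enough that $\iota(Y_I)\subset\cX_I$. Let $I$ have $i_+$ odd and $i_-$ even elements. Removing the half-disks gives
\begin{equation}\label{smaller}
Y_I\simeq\Rat_{a-i_+,\,b-i_-},\qquad\cX_I\simeq\cX_{a-i_+,\,b-i_-},
\end{equation}
where both spaces are empty if an index is negative. Under these equivalences $\iota$ restricts to the map $\iota$ of lower degree, because the discarded linear factors of $PQ$ can be deformed to $1$ on the remaining disk.

\subsection{The recursion for contact structures}

Normalize $f=w^m$ near $\partial D$. The dividing set of $\partial V$ crosses each meridian $\theta=\pm\pi/2$ over the points $w_j$, $j\in\Z/2n$. Cut $\partial V$ along one of these meridians. Divide the resulting annulus into $2n$ vertical \dfn{strips} centered at the $w_j$, with $j$ increasing to the right. Each strip has a top and a bottom endpoint, and an upper and a lower endpoint on each side. Its three dividing arcs join
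\begin{center}
top to upper right,\quad upper left to lower right,\quad lower left to bottom.
\end{center}
Let $b_j$ be the attaching arc in the $j$th strip that crosses these three arcs. It is isotopic to an arc of a meridian. So a bypass along $b_j$ inside $V$ changes the slope from $-n$ to $-n+1$. Of the two ways to rotate the three arcs, the one with this effect replaces the strip by its left-right mirror image. We call this \dfn{flipping} the strip.

Close up the top and bottom of the annulus by disks carrying noncrossing matchings, in such a way that the dividing set of the sphere is connected. Let $\Delta$ be the simplicial complex of those $I\subset\{1,\dots,2n-2\}$ for which the tight ball contains disjoint bypasses along all $b_j$, $j\in I$. A bypass exists in a tight ball exactly when it leaves the dividing set connected \cite{Ho2}. Hence $I\in\Delta$ if and only if its strips can be flipped one at a time without disconnecting the dividing set. If this works in one order, then it works in every order.

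\begin{lem}\label{ball}
For $n\geq2$ the complex $\Delta$ is contractible.
\end{lem}

\begin{proof}
We induct on $n$. The top matching has at least two chords joining cyclically adjacent points. So it has one joining $j$ to $j+1$ with $-1\leq j\leq2n-4$. Flipping only the strip $j+1$ would close this chord into a separate circle. Therefore $j+1$ is not a vertex of $\Delta$.

If neither $j$ nor $j+1$ is flipped, these two strips join the two left endpoints of the strip $j+2$ to each other. Flipping $j+2$ then leaves the dividing set unchanged up to isotopy. Since $1\leq j+2\leq2n-2$, the simplices of $\Delta$ not containing $j$ form a cone with apex $j+2$. If $j$ is not a vertex, we are done.

Otherwise $j\geq1$ and $n\geq3$. Flip $j$. The strips $j$ and $j+1$ together now carry the upper and lower strands straight across, and they join their two bottom endpoints to each other. Deleting both strips gives a connected configuration of $2n-2$ strips, in which $2n-4$ consecutive strips may be flipped. Its complex is the link of $j$, which is therefore contractible by induction. So $\Delta$ is the union of two cones along a contractible subcomplex.
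\end{proof}

\begin{prop}\label{contactrec}
The map $\hocolim_{I\neq\emptyset}\cX_I\to\cX_{a,b}$ is an equivalence.
\end{prop}

\begin{proof}
The solid torus over $B_j$ has boundary slope $-2$. Its meridional disk provides a bypass along $b_j$ for one of the two types $(1,0)$ and $(0,1)$. Which one depends on the dividing curve through the midpoint of $b_j$, and so it alternates with $j$. Choose the meridian $\theta=\pm\pi/2$ so that it is the type prescribed in $\cX_I$. Fix such a structure over each $B_j$, and a bypass in it. After an isotopy, the bypass misses a thin slab of meridional disks around our meridian.

Let $\cX_I^{\mathrm{byp}}$ consist of the structures with the fixed germ along $\partial V$ and along the bypasses with $j\in I$. Its subspace in which the whole structure over these $B_j$ is fixed also lies in $\cX_I$. The inclusion of this subspace in $\cX_I$ is an equivalence, since $\cX_{1,0}$ and $\cX_{0,1}$ are contractible. Its inclusion in $\cX_I^{\mathrm{byp}}$ is one too, since removing the bypass from $B_j\times S^1$ leaves an invariant collar of the inner annulus. These inclusions are natural in $I$, so we may replace $\cX_I$ by $\cX_I^{\mathrm{byp}}$.

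Apply the Cutting Lemma, with disks in the thin slab, to all the spaces $\cX_I^{\mathrm{byp}}$ at once. Fix $(\mathbf t,\mathbf\Gamma)$ occurring for $I=\emptyset$. The pieces are balls, and one of them contains all the arcs $b_j$. Let $\Delta$ be its complex. Cutting this ball along bypasses leaves a ball. So by Theorem~\ref{EMthm}, the space $\cX_I^{\mathrm{byp}}(\mathbf t,\mathbf\Gamma)$ is contractible if $I\in\Delta$ and is empty otherwise. The homotopy colimit over $I\neq\emptyset$ is therefore $\Delta$, which is contractible by Lemma~\ref{ball}. Thus our map is an equivalence in each simplicial degree, and hence on realizations.
\end{proof}

\subsection{The recursion for polynomials}

Let $Y$ be the union of the open sets $Y_{\{j\}}$, so that $Y\simeq\hocolim_{I\neq\emptyset}Y_I$.

\begin{lem}\label{ratrec}
The inclusion $Y\to\Rat_{a,b}$ is surjective on all homotopy groups.
\end{lem}

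\begin{proof}
Identify the interior of $D$ with $\C$ by a homeomorphism that takes $B_j^+$ to the sector
$$|w|\geq1,\qquad|\arg w-\pi(j-1)/m|\leq\pi/4m.$$
Let $\Rat'\subset\Rat_{a,b}$ consist of the pairs whose roots lie in a small fixed disk about $0$. This inclusion is an equivalence. For $x=(P,Q)\in\Rat'$, let $F$ be the monic polynomial of degree $m$ with
$$F\equiv c\pmod P,\qquad F\equiv-c\pmod Q.$$
Here $c>0$ depends continuously on $x$, and is so small that $\re F$ has the sign $(-1)^{j-1}$ on the $j$th sector.

By the maximum principle, the zero set of $\re F$ is a forest with $2m$ ends, each tree having at least two ends. So its complement has at least $m+1$ components, all of them disks. Let the component $\Omega$ contain $s_\Omega$ sectors and $r_\Omega$ roots of $PQ$. It maps under $F$ onto a half-plane with degree $s_\Omega$, and its roots all map to the same point $\pm c$. Hence $r_\Omega\leq s_\Omega$. Since $\sum(s_\Omega-r_\Omega)=2m-m=m$, some component $\Omega_0$ has $r_{\Omega_0}=s_{\Omega_0}\geq1$.

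Let $Z(x)=\prod_\Omega\Sym^{r_\Omega}(\Omega)\subset\Rat_{a,b}$ be the set of pairs obtained from $x$ by moving each root within its own component. It is contractible. The set $Z(x)\cap Y_I$ is nonempty exactly when each $\Omega$ contains at most $r_\Omega$ of the sectors indexed by $I$. It is then a product of symmetric powers of disks, and so it is contractible. In the nerve of this cover of $Z(x)\cap Y$, any sector of $\Omega_0$ is a cone point. Therefore $Z(x)\cap Y$ is contractible.

The set $E=\{(x,y):y\in Z(x)\}$ is open in $\Rat'\times\Rat_{a,b}$, and so is its subset $E_Y$ where $y\in Y$. Their projections to $\Rat'$ are thus microfibrations with contractible fibers, and such maps are equivalences \cite[Lemma~2.2]{W}. The diagonal is a section of $E$, so the second projection $E\to\Rat_{a,b}$ is an equivalence. Hence so is the composite $E_Y\to Y\to\Rat_{a,b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
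We show by induction on $m$ that $\iota$ is an equivalence. For $m=0$ both spaces are contractible. For $m\geq1$, the maps $Y_I\to\cX_I$ with $I\neq\emptyset$ are equivalences, by \eqref{smaller} and induction. By Proposition~\ref{contactrec}, the composite
$$Y\longrightarrow\Rat_{a,b}\longrightarrow\cX_{a,b}$$
is then an equivalence. So the first map is injective on homotopy groups. It is also surjective by Lemma~\ref{ratrec}. Hence both maps are equivalences.
\end{proof}

\end{document}
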